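\documentclass[12pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\allowdisplaybreaks

\title{A limit theorem for van der Corput curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\Lip}{\mathrm{Lip}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\begin{abstract}
The partial sums of $\sum \exp(2\pi i f(n))$ trace a curve in the plane. We determine the local statistics of this curve for an arbitrary phase whose third derivative is small and slowly varying. A randomly placed piece with $|f'''/6|^{-1/3}$ terms converges, after rescaling, to a random curve that does not depend on $f$, and the error term has a power saving. Shorter pieces converge to the theta process, which was previously obtained from quadratic phases with a random coefficient. The results apply to $f(n)=n^\gamma$ for $3/2<\gamma<3$, $\gamma\ne2$, a range that fails at both endpoints, and to sums of $n^{it}$ of polynomial length at each individual height $t$.
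\end{abstract}

\maketitle

\section{Introduction}

Write $e(x)=e^{2\pi i x}$. Joining the consecutive partial sums of $\sum e(f(n))$ by line segments gives a curve $S(t)$ with
\[
S(t')-S(t)=\int_t^{t'} e(f(\lceil r\rceil))\,dr,
\]
which we call the van der Corput curve of $f$. We ask what a typical piece of it looks like. That is, we choose $x$ at random and seek the law of the rescaled curve
\begin{equation}\label{eq:piece}
Z_{x,K}(s)=\frac{S(x+Ks)-S(x)}{\sqrt K},\qquad 0\le s\le 1 .
\end{equation}

When $f''$ is small the curve is a chain of spirals, one for each integer value of $f'$; see \cite{BG,DMF,De}. The van der Corput transform replaces it by the polygon through the centers of the spirals. Vandehey \cite{Va} made the error term in the transform precise enough to follow the curve around an individual spiral, and asked how such results relate to the geometry of the curves. For a piece containing many spirals, however, the transform only exchanges one unknown curve for another.

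The quadratic case is the exception, because there the transform can be iterated. Limit laws for quadratic sums were found by Jurkat and van Horne \cite{JvH} and Marklof \cite{Ma}, and for the curves by Cellarosi \cite{Ce} and Cellarosi and Marklof \cite{CM}. The following is a special case of the results of the last paper.

\begin{thm}[Cellarosi and Marklof]\label{thm:CM}
Let $f(n)=\alpha n^2/2+\beta n$, where $\beta$ is irrational and $\alpha$ is uniform in $[0,1]$. As $K\to\infty$, the curve $Z_{0,K}$ converges in law to a random continuous curve $Y$, the \emph{theta process}. Moreover $\Pp(|Y(1)|>R)\asymp R^{-6}$ for large $R$.
\end{thm}

There are related theorems for incomplete Gauss sums \cite{DA} and for quadratic forms in several variables \cite{GMO}. In all of these the phase is exactly quadratic and a coefficient is random. We show that the theta process also governs the curve of a single fixed phase of general shape. Put
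\begin{equation}\label{eq:Zdef}
Z_\kappa(s)=\int_0^s e(\kappa r^3)\,dY(r):=e(\kappa s^3)Y(s)-\int_0^s Y(r)\,d\,e(\kappa r^3),
\end{equation}
so that $Z_0=Y$. Let $\dist$ denote the bounded Lipschitz distance between laws on $C[0,1]$, which metrizes convergence in law.

\begin{thm}\label{thm:main}
There is an absolute constant $c>0$ with the following property. Let $0<\eta\le 1/2$ and $\lambda>0$, and let $f\in C^3(\R)$ be real-valued. Suppose that
\begin{equation}\label{eq:hyp}
|f'''-6\lambda|\le 6\lambda\eta,\qquad K\ge \frac1\eta,\qquad \lambda K(b-a)\ge\frac1\eta,
\end{equation}
and that $\kappa=\lambda K^3$ is at most $\eta^{-c}$. If $x$ is uniform in $[a,b]$, then
\[
\dist(Z_{x,K},Z_\kappa)\ll \eta^c,
\]
with an absolute implied constant.
\end{thm}

There is no Diophantine condition, no restriction on $f'$ or $f''$, and no use of a fourth derivative. The hypotheses are local, since a phase given on an interval can be extended with $f'''$ constant outside it. For phases of the usual shape we obtain the following.

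\begin{cor}\label{cor:fixed}
Let $F\in C^3[1/2,3]$ satisfy $F'''>0$, and let $f(x)=TF(x/N)$. Let $x$ be uniform in $[N,2N]$. For $\kappa>0$, which may vary with $N$ and $T$, put
\[
K(x)=\Bigl(\frac{6\kappa}{f'''(x)}\Bigr)^{1/3},\qquad
Q=\kappa^{1/3}\min\Bigl\{\frac{N}{T^{1/3}},\frac{T^{2/3}}{N}\Bigr\}.
\]
\begin{enumerate}
\item If $\kappa$ is bounded and $Q\to\infty$, then $\dist(Z_{x,K(x)},Z_\kappa)\to0$.
\item If $F'''$ is H\"older continuous and $\epsilon>0$, there is $\delta=\delta(F,\epsilon)>0$ such that $\dist(Z_{x,K(x)},Z_\kappa)\ll_{F,\epsilon} N^{-\delta}$ whenever $Q\ge N^\epsilon$ and $\kappa\le N^\delta$.
\end{enumerate}
\end{cor}

Phases with $F'''<0$ are covered by conjugation. With $\kappa=1$, the corollary says that the same curve $Z_1$ is the limit for every $F$, as long as $T/N^{3/2}\to\infty$ and $T/N^3\to0$. With $\kappa\to0$ the limit is the theta process itself.

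For example, take $f(x)=(t/2\pi)\log x$ and $t^{1/3+\epsilon}\le N\le t^{2/3-\epsilon}$. For \emph{every} large $t$, the sum
\[
K^{-1/2}\sum_{x<n\le x+K}n^{it},\qquad K=x(6\pi/t)^{1/3},
\]
has the law of $Z_1(1)$, up to a negative power of $t$. At $N=t^{1/2}$ these sums have about $t^{1/6}$ terms. For comparison, the analogous question for an individual Dirichlet character of large prime modulus $q$ goes back to Davenport and Erd\H{o}s \cite{DE}, and the limit theorem there is known for sums with $q^{o(1)}$ terms \cite{La}; see \cite{Ha} for longer sums.

Corollary \ref{cor:fixed} with $\kappa=1$ also covers $f(x)=\alpha x^\gamma$ for all $\alpha\ne0$ and all $3/2<\gamma<3$, $\gamma\ne2$. Neither endpoint can be included. For $f(x)=x^3$ the curve is a straight line. For $f(x)=(x/3)^{3/2}$, the example studied in \cite{Va}, every term of the transformed sum has argument $\pi/4$. The curve therefore drifts in that direction, whereas $Z_1$ is invariant under rotation.

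Rotation invariance also has a consequence for the size of sums. Van der Corput's third derivative test \cite{GK} gives the bound $O((b-a)\lambda^{1/6})$ when $f'''\asymp\lambda$ and $b-a\ge\lambda^{-2/3}$. This is never attained when $f'''$ is nearly constant and the interval is somewhat longer.

\begin{cor}\label{cor:test}
There is an absolute $c>0$ with the following property. Suppose that $0<\eta\le1/2$, $0<\lambda\le\eta^3$ and $b-a\ge\eta^{-1}\lambda^{-2/3}$, and that $f\in C^3[a,b]$ satisfies $|f'''-6\lambda|\le6\lambda\eta$. Then
\[
\sum_{a<n\le b}e(f(n))\ll\eta^c(b-a)\lambda^{1/6}.
\]
\end{cor}

For very smooth phases, much stronger bounds are known \cite{BI,Bo}. The point here is that continuity of $f'''$ already gives a saving, and any H\"older condition gives a power saving.

The closest earlier argument is that of Elkies and McMullen \cite{EM} on the gaps of $\sqrt n$ modulo $1$. The unipotent flow below is a lift of theirs, and one could use Ratner's theorem, as they do, to obtain a version of our result without a rate. Effective theorems for particular families of orbits were proved with Kloosterman sums by Str\"ombergsson \cite{St2} and by Browning and Vinogradov \cite{BV}. A $C^3$ phase follows an orbit only approximately and for a short time, so we prove a maximal inequality instead. We do not determine the limit of $Z_\kappa$ as $\kappa\to\infty$; see Section \ref{sec:questions}.

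Section \ref{sec:notation} lists notation, and Section \ref{sec:heuristics} explains the method. Section \ref{sec:details} constructs the limit, states the two theorems on which Theorem \ref{thm:main} rests, and proves the corollaries. Section \ref{sec:lemmas} collects lemmas. The theorems are proved in Sections \ref{sec:max}--\ref{sec:mainproof}.

\section{Notation}\label{sec:notation}

The letters $c$ and $C$ denote positive absolute constants that may change from one occurrence to the next. Implied constants are absolute unless we say otherwise.

We write $\|Z\|$ for the supremum norm on $[0,1]$. For random curves, $\dist(Z,Z')$ is the supremum of $|\E\Phi(Z)-\E\Phi(Z')|$ over all $1$-Lipschitz maps $\Phi:C[0,1]\to[-1,1]$. The pairing $\langle\Theta,\psi\rangle$ of a tempered distribution with a Schwartz function is bilinear, and $\delta_t$ is the unit mass at $t$.

For vectors in $\R^2$ we put $w\wedge\xi=w_1\xi_2-w_2\xi_1$. Let $\cL$ be the space of lattices of covolume $1$ in $\R^2$, with invariant probability measure $d\Lambda$. Let $\sigma(\Lambda)\le2$ be the length of a shortest nonzero vector of $\Lambda$. Siegel's formula \cite{Si} states that
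\begin{equation}\label{eq:siegel}
\int_\cL\sum_{0\ne w\in\Lambda}h(w)\,d\Lambda=\int_{\R^2}h(w)\,dw\qquad(h\ge0).
\end{equation}
In particular $\{\sigma\le r\}$ has measure $O(r^2)$. Finally, put
\[
\Lambda(K,y)=\{(m/K,\,K(my+n)):m,n\in\Z\}\in\cL.
\]

\section{Heuristics and the ideas of the proof}\label{sec:heuristics}

Consider the plane curve $(x,f'(x))$. The van der Corput transform interchanges its two coordinates, and adding $n(n+1)/2$ to $f$ shears it. Both operations preserve the affine arclength $|f'''|^{1/3}dx$. So $|f'''|^{-1/3}$ terms is the natural unit of length. It is also the longest range on which $f$ stays close to its quadratic Taylor polynomial.

The quadratic sum attached to the point $x$ is a point $\Theta_x$ of a six-dimensional homogeneous space $\cX$. This space fibers over $\cL$. The position in the base depends only on $f''(x)$, and it is equidistributed by known results on horocycles. The position in the fiber depends on $f(x)$, $f'(x)$ and $x$ modulo $1$, after a change of basis determined by the continued fraction of $f''(x)$. This is the difficult part.

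We do not try to locate the point in its fiber. Instead we use the fact that, as $x$ increases, $\Theta_x$ follows a unipotent flow for a while. We show that over most points of the base, \emph{every} point of the fiber gives nearly the same time average. It is then enough to know the distribution in the base.

For the Fourier series on a fiber, a very small dilation of the base lattice multiplies the coefficients by a nonlinear phase. A change of position within the fiber multiplies them by a linear phase. One sequence of coefficients cannot correlate with many different nonlinear phases, whatever linear phases are attached to them. This gives the maximal inequality.

\section{Details of the theorems}\label{sec:details}

\subsection{The space $\cX$}\label{sec:space}

Let $G$ be the group of unitary operators on $L^2(\R)$ generated by the Fourier transform and by
\[
\tau_h\psi(s)=\psi(s-h),\qquad m_P\psi(s)=e(P(s))\psi(s),\qquad D_\alpha\psi(s)=\alpha^{1/2}\psi(\alpha s),
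\]
where $\alpha>0$ and $P$ is a real polynomial of degree at most $2$. This is the Jacobi group. We recall some standard facts \cite{Fo,CM}.

The group $G$ is a six-dimensional Lie group that acts smoothly on the Schwartz space, and hence on tempered distributions. Modulo the scalars $e(t)$, it is the group of area-preserving, orientation-preserving affine maps of the plane. The three operators above act by
\[
(s,\omega)\mapsto(s+h,\omega),\qquad (s,\omega)\mapsto(s,\omega+P'(s)),\qquad (s,\omega)\mapsto(s/\alpha,\alpha\omega).
\]
Write $\bar g$ for the linear part of the map attached to $g$, and put $\rho(\xi)=m_{\xi_2s}\tau_{\xi_1}$. Then $g\rho(\xi)g^{-1}$ is a scalar multiple of $\rho(\bar g\xi)$. The Lie algebra of $G$ may be identified with the polynomials of degree at most $2$ in $(s,\omega)$, and $\Ad$ acts on it by substitution.

The comb $\Theta_\Z=\sum_n\delta_n$ is fixed by $\tau_1$, $m_s$, $m_{s(s+1)/2}$ and the Fourier transform, and its stabilizer is a lattice in $G$. Let $\cX=G\Theta_\Z$, with invariant probability measure $\mu$. For $\Theta=g\Theta_\Z$, the vectors $\xi$ for which $\Theta$ is an eigenvector of $\rho(\xi)$ form the lattice $\pi\Theta=\bar g\Z^2$. The fiber of $\pi:\cX\to\cL$ through $\Theta$ is compact and consists of the points $e(t)\rho(\xi)\Theta$. We write $\varphi^\flat$ for the mean of a function $\varphi$ over the fibers, so that $\int\varphi\,d\mu=\int\varphi^\flat\,d\Lambda$. Functions on $\cL$ are regarded as functions on $\cX$.

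Fix a basis and a norm for the Lie algebra. Let $\|\varphi\|_k$ be the largest supremum norm of a Lie derivative of $\varphi$ of order at most $k$, and let
\[
\|\varphi\|_\Lip=\|\varphi\|_0+\sup_{\Theta,\ 0<|X|\le1}\frac{|\varphi(\exp(X)\Theta)-\varphi(\Theta)|}{|X|}.
\]
Taking fiber means does not increase these norms. Composition with $g$ multiplies them by at most $O(\|\Ad g\|^k)$ and $O(\|\Ad g\|)$ respectively.

Convolution with a smooth bump of width $r$ on $G$ changes $\varphi$ by $O(r\|\varphi\|_\Lip)$ and produces a function of $k$-th norm $O(r^{-k}\|\varphi\|_0)$. So an equidistribution estimate with error $\eta^c\|\varphi\|_k$ implies one with error $\eta^{c'}\|\varphi\|_\Lip$. We call this \emph{smoothing}.

\subsection{The limit curve}

Fix a smooth nonincreasing function $\chi$ that equals $1$ on $(-\infty,-1]$ and $0$ on $[1,\infty)$. For $\Theta\in\cX$ put
\[
Y^\epsilon_\Theta(s)=\Bigl\langle\Theta,\ \chi\Bigl(\frac{\cdot-s}{\epsilon}\Bigr)-\chi\Bigl(\frac{\cdot}{\epsilon}\Bigr)\Bigr\rangle .
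\]
When $\Theta$ has law $\mu$, these functions converge uniformly almost surely as $\epsilon=2^{-j}\to0$, by Proposition \ref{prop:limit} below. The limit is $\Theta$ tested against the indicator of $[0,s]$, which is the theta process $Y(s)$ of \cite{CM}. The process $Z_\kappa$ is then given by \eqref{eq:Zdef}. It is not Gaussian, since $Y$ can be recovered from it by a linear map and has the heavy tail of Theorem \ref{thm:CM}.

\subsection{Statement of the theorems and proofs of the corollaries}

Let $P_x$ be the quadratic Taylor polynomial of $f$ at $x$, and define
\[
\Theta_{x,K}=K^{-1/2}\sum_{n\in\Z}e(P_x(n))\,\delta_{(n-x)/K}\in\cX .
\]
Its lattice is $\pi\Theta_{x,K}=\Lambda(K,f''(x))$.

\begin{thm}\label{thm:equi}
There are absolute constants $c_0,c>0$ such that the following holds. Assume \eqref{eq:hyp} and $\kappa=\lambda K^3\le\eta^{-c_0}$, and let $x$ be uniform in $[a,b]$. Then
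\[
\E\varphi(\Theta_{x,K})=\int\varphi\,d\mu+O(\eta^c\|\varphi\|_\Lip).
\]
\end{thm}

The flow mentioned in Section \ref{sec:heuristics} is
\[
u^\kappa_h=m_{\kappa((s+h)^3-s^3)}\tau_{-h}\in G.
\]
It is the conjugate of $\tau_{-h}$ by multiplication by $e(\kappa s^3)$, so it is a one-parameter group in $h$. It acts on the plane by
\begin{equation}\label{eq:flow}
(s,\omega)\mapsto(s-h,\ \omega+6\kappa hs-3\kappa h^2).
\end{equation}
Hence $\|\Ad u_h^\kappa\|\ll(1+|h|)^4$ for $0\le\kappa\le1$. Put
\[
A_L\varphi(\Theta)=\frac1L\int_0^L\varphi(u_h^\kappa\Theta)\,dh,\qquad
M_L\varphi(\Lambda)=\max_{\pi\Theta=\Lambda}|A_L\varphi(\Theta)|.
\]

\begin{thm}\label{thm:max}
Let $\kappa\in\{0,1\}$ and $L\ge2$. If $\varphi^\flat=0$, then
\[
\int_\cL M_L\varphi\,d\Lambda\ll L^{-c}\|\varphi\|_5 .
\]
\end{thm}

We now deduce the corollaries from Theorem \ref{thm:main}, using the estimates of Section \ref{sec:lemmas}.

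\begin{proof}[Proof of Corollary \ref{cor:fixed}]
Constants may depend on $F$, and we may suppose that $Q$ is large. Cut $[N,2N]$ into $J=\lceil Q^{1/2}\rceil$ equal intervals. On one of them, say $[a,b]$, let $6\lambda$ be the minimum of $f'''$, and put $K=(\kappa/\lambda)^{1/3}$. Then $K\gg Q$ and $\lambda K(b-a)\gg Q^{1/2}$. So \eqref{eq:hyp} holds on $[a,b]$ for any
\[
\eta\ge C_F\bigl(Q^{-1/2}+\omega_F(1/J)\bigr),
\]
where $\omega_F$ is the modulus of continuity of $F'''$. We may therefore take $\eta\to0$ in part (1), and take $\eta$ to be a fixed negative power of $N$ in part (2).

Extend $f$ from $[a,b]$ to $\R$ with $f'''$ constant on each side. This changes $Z_{x,K}$ for a proportion $O(K/(b-a))=O(\kappa\eta^2)$ of the points $x$. Theorem \ref{thm:main} now gives $\dist(Z_{x,K},Z_\kappa)\ll\eta^c$.

It remains to replace $K$ by $K(x)=\theta K$, where $1-\eta\le\theta\le1$. We have $Z_{x,\theta K}(s)=\theta^{-1/2}Z_{x,K}(\theta s)$. The functional
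\[
Z\mapsto\min\Bigl\{1,\ \sup_{1-\eta\le\theta\le1}\|\theta^{-1/2}Z(\theta\,\cdot)-Z\|\Bigr\}
\]
is $3$-Lipschitz. Its mean on $Z_\kappa$ is $O((1+\kappa)\eta^{1/2})$ by Proposition \ref{prop:limit}. So its mean on $Z_{x,K}$ is $O(\eta^c)$, provided $\delta$ is small enough in part (2). Averaging over the $J$ intervals completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:test}]
Extend $f$ as above and take $K=\lambda^{-1/3}$. Since $|S(t')-S(t)|\le|t'-t|$, averaging $S(x+K)-S(x)$ over $[a,b]$ gives
\[
\sum_{a<n\le b}e(f(n))=(b-a)\lambda^{1/6}\,\E Z_{x,K}(1)+O(K).
\]
Here $K\le\eta(b-a)\lambda^{1/6}$. Partial summation and Lemmas \ref{lem:weyl} and \ref{lem:short} show that $\E|Z_{x,K}(1)|^{3/2}\ll1$. For $R\ge1$, the function $z\min\{1,R/|z|\}$ has mean zero at $z=Z_1(1)$, by rotation invariance. Theorem \ref{thm:main} therefore gives $\E Z_{x,K}(1)\ll R^{-1/2}+R\eta^c$. Take $R=\eta^{-c/2}$.
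\end{proof}

\section{Lemmas and propositions}\label{sec:lemmas}

We begin with the equidistribution of horocycles.

\begin{lem}[Str\"ombergsson; a special case of Theorem 1 in \cite{St1}]\label{lem:horo}
Let $\Lambda\in\cL$ and $T\ge10$. Put $r=T\sigma(\diag(T^{1/2},T^{-1/2})\Lambda)^2$. For a function $\psi$ on $\cL$,
\[
\frac1T\int_0^T\psi\left(\begin{pmatrix}1&0\\t&1\end{pmatrix}\Lambda\right)dt=\int\psi\,d\Lambda+O(r^{-1/3}\|\psi\|_4).
\]
\end{lem}

Under \eqref{eq:hyp}, the variable $y=f''(x)$ ranges over an interval whose length $\ell$ satisfies
\begin{equation}\label{eq:ell}
K\ell\ge3/\eta,
\end{equation}
and its density is within a factor $1+O(\eta)$ of the uniform density.

\begin{prop}\label{prop:base}
Under \eqref{eq:hyp}, for a function $\psi$ on $\cL$,
\[
\E\psi(\Lambda(K,f''(x)))=\int\psi\,d\Lambda+O(\eta^c\|\psi\|_\Lip).
\]
\end{prop}

\begin{proof}
We may suppose that $y$ is uniform. Then $\Lambda(K,y)$ runs over a horocycle segment of length $T=K^2\ell\ge12$. The rescaled lattice in Lemma \ref{lem:horo} has the form $\Lambda(\ell^{-1/2},y_0)$, for which $\sigma^2\ge\min\{\ell,1/\ell\}$. So $r\ge\min\{K\ell,K\}^2\ge\eta^{-2}$. Smoothing finishes the proof.
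\end{proof}

Next we need Weyl's inequality without a logarithm, in terms of lattices.

\begin{lem}\label{lem:weyl}
Let $H\ge1$, and let $I$ be a set of at most $2H$ consecutive integers. For all real $y$ and $\beta$,
\[
\sum_{n\in I}e(yn^2/2+\beta n)\ll H^{1/2}\sigma(\Lambda(H,y))^{-1/2}.
\]
\end{lem}

\begin{proof}
By Theorem 6 of Fiedler, Jurkat and K\"orner \cite{FJK}, the sum is $O(Hq^{-1/2}+q^{1/2})$ whenever $|y-p/q|\le q^{-2}$ and $(p,q)=1$. Take consecutive convergents of $y$ with denominators $q\le H<q'$, putting $q'=\infty$ if the expansion ends at $q$. Applying the bound to both gives
\[
\sum_{n\in I}e(yn^2/2+\beta n)\ll\min\{Hq^{-1/2},q'^{1/2}\}=H^{1/2}\max\{q/H,H/q'\}^{-1/2}.
\]
The lattice vector $(q/H,H(qy-p))$ has length at most $q/H+H/q'$, which proves the lemma.
\end{proof}

\begin{lem}\label{lem:short}
Let $H\ge1$, and let $y$ have density $O(1/\ell)$ on an interval of length $\ell$. For $0<r<1$,
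\[
\Pp\bigl(\sigma(\Lambda(H,y))\le r\bigr)\ll r^2+\frac r{H\ell}.
\]
Consequently $\E\,\sigma(\Lambda(H,y))^{-1/2}\ll1+(H\ell)^{-1/2}$.
\end{lem}

\begin{proof}
A shortest vector is primitive, and the vertical vectors have length at least $1$. So the event implies $|y-p/q|\le r/(qH)$ for a reduced fraction with $1\le q\le rH$. Fractions with $R\le q<2R$ are $(2R)^{-2}$ apart, and $r/(RH)\le R^{-2}$ when $R\le rH$. So only $O(R^2\ell+1)$ of them matter. Summing over powers of two, we find that the set of such $y$ has measure
\[
\ll\sum_{1\le R\le rH}(R^2\ell+1)\frac r{RH}\ll r^2\ell+\frac rH.
\]
The second assertion follows by integration.
\end{proof}

The counterpart of Lemma \ref{lem:weyl} for general points of $\cX$ is the standard bound for theta functions in the cusp.

\begin{lem}\label{lem:height}
There is a Schwartz seminorm $\mathcal N$ such that
\[
|\langle\Theta,\psi\rangle|\le\sigma(\pi\Theta)^{-1/2}\mathcal N(\psi)\qquad(\Theta\in\cX).
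\]
\end{lem}

\begin{proof}
Write $\sigma=\sigma(\pi\Theta)$. Rotate a shortest vector to the vertical and apply a bounded shear. This shows that $\pi\Theta=\bar g(\sigma^{-1}\Z\times\sigma\Z)$ with $g$ in a fixed compact subset of $G$. So $g^{-1}\Theta$ lies in the fiber of $D_\sigma\Theta_\Z$. It is therefore a sum of point masses of modulus $\sigma^{-1/2}$, spaced $1/\sigma\ge1/2$ apart. The lemma follows because compact subsets of $G$ act equicontinuously on the Schwartz space.
\end{proof}

For $\kappa=0$ the following properties are known \cite{CM}. We include the short proofs.

\begin{prop}\label{prop:limit}
Let $\Theta$ have law $\mu$. The limit $Y$ exists almost surely, and for $\epsilon=2^{-j}\le1$,
\[
\E\sup_s|Y(s)-Y_\Theta^\epsilon(s)|\ll\epsilon^{1/2},\qquad
\E\sup_{|s-s'|\le\epsilon}|Y(s)-Y(s')|\ll\epsilon^{1/2}.
\]
The process $Z_\kappa$ is invariant in law under rotations, has stationary increments, and satisfies
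\[
\E|Z_\kappa(s)|^2=s,\qquad\E|Z_\kappa(s)|^4=2s^2\qquad(s\ge0).
\]
For $\kappa>0$ it has the law of $s\mapsto\kappa^{-1/6}Z_1(\kappa^{1/3}s)$.
\end{prop}

\begin{proof}
For a fixed Schwartz function $\psi$, Lemma \ref{lem:height} gives
\[
\Bigl\langle\Theta,\psi\Bigl(\frac{\cdot-s}\epsilon\Bigr)\Bigr\rangle
=\epsilon^{1/2}\langle D_\epsilon\tau_{-s}\Theta,\psi\rangle
\ll_\psi\epsilon^{1/2}\sigma(\bar D_\epsilon\pi\Theta)^{-1/2}.
\]
The right side does not depend on $s$ and has mean $O(\epsilon^{1/2})$. With $\psi(r)=\chi(r)-\chi(2r)$, this bounds $Y_\Theta^\epsilon-Y_\Theta^{\epsilon/2}$, which gives the convergence and the first estimate. With $\psi=\chi'$, it bounds $\epsilon$ times the derivative of $Y_\Theta^\epsilon$, which gives the second.

For a Schwartz function $\psi$, the function $\xi\mapsto|\langle\rho(\xi)\Theta,\bar\psi\rangle|^2$ has period lattice $\pi\Theta$. Its Fourier coefficients have moduli $|\langle\rho(w)\psi,\bar\psi\rangle|$, for $w\in\pi\Theta$. For $\Theta_\Z$ this follows by expanding the square, and the general case follows by applying an element of $G$. The constant term shows that $\E|\langle\Theta,\bar\psi\rangle|^2=\|\psi\|_{L^2}^2$. By Parseval's identity, \eqref{eq:siegel} and Plancherel's theorem,
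\[
\E|\langle\Theta,\bar\psi\rangle|^4=\|\psi\|_{L^2}^4+\int_{\R^2}|\langle\rho(w)\psi,\bar\psi\rangle|^2\,dw=2\|\psi\|_{L^2}^4 .
\]
So the pairing extends to a continuous map $L^2(\R)\to L^4(\mu)$. By \eqref{eq:Zdef}, this map sends $e(\kappa r^3)1_{[0,s]}(r)$ to $Z_\kappa(s)$, which gives the moments. The three symmetries follow from the invariance of $\mu$ under the scalars, under $u_h^\kappa$ and under $D_\alpha$.
\end{proof}

\section{Proof of Theorem \ref{thm:max}}\label{sec:max}

In the first three subsections we assume that $\varphi$ is invariant under the scalars, that $\varphi^\flat=0$ and that $\|\varphi\|_3\le1$. We prove
\begin{equation}\label{eq:scalarcase}
\int M_L\varphi\,d\Lambda\ll L^{-c}.
\end{equation}

\subsection{The Fourier expansion on a fiber}

Let $\pi\Theta=\Lambda$. The function $\xi\mapsto\varphi(\rho(\xi)\Theta)$ is $\Lambda$-periodic and has mean zero. Since $\Lambda$ has covolume $1$, we may write
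\begin{equation}\label{eq:fourier}
\varphi(\rho(\xi)\Theta)=\sum_{0\ne w\in\Lambda}\hat\varphi(\Theta,w)e(w\wedge\xi),\qquad\hat\varphi(\Theta,w)\ll(1+|w|)^{-3}.
\end{equation}
If $\kappa=0$, then $u_h^0=\rho(-h,0)$, so that
\[
M_L\varphi(\Lambda)\ll\sum_{0\ne w\in\Lambda}(1+|w|)^{-3}\min\Bigl\{1,\frac1{L|w_2|}\Bigr\}.
\]
Now \eqref{eq:scalarcase} follows from \eqref{eq:siegel}.

\subsection{Dilating the lattice}

Let $\kappa=1$. Write $u_t=u_t^1$ and $n_t=\bar u_t$, so that $n_tw=(w_1,w_2+6tw_1)$. Let $0\le\theta\le1/L$ and $\alpha=(1-\theta)^{1/3}$. Comparing the affine maps by means of \eqref{eq:flow}, we find that, up to a scalar,
\[
u_{\alpha^2t}D_\alpha=D_\alpha\,\rho(\theta t,3\theta t^2)\,u_t .
\]
Substitute $h=\alpha^2t$ in the definition of $A_L$. Since $D_\alpha$ is within $O(\theta)$ of the identity,
\[
A_L\varphi(D_\alpha\rho(\xi)\Theta)=\frac1L\int_0^L\varphi\bigl(\rho\bigl(n_t\xi+\theta(t,3t^2)\bigr)u_t\Theta\bigr)\,dt+O(1/L).
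\]
Put $q(w)=w_2^2/(12w_1)$. For $w_1\ne0$ we have
\[
n_tw\wedge(t,3t^2)=-tw_2-3t^2w_1=q(w)-q(n_tw).
\]
We expand the integrand by \eqref{eq:fourier} at the point $u_t\Theta$. A vector $w\in\Lambda$ with $w_1\ne0$ contributes
\[
\hat\varphi(u_t\Theta,n_tw)\,e\bigl(w\wedge\xi+\theta q(w)-\theta q(n_tw)\bigr).
\]

Let $B\ge1$ be a parameter, and let
\[
\Omega=\{z\in\R^2:1/B\le|z_1|\le B,\ |z_2|\le B\}.
\]
We discard all terms with $n_tw\notin\Omega$. In the other terms we drop $\theta q(n_tw)$, which is $O(B^3/L)$. The total error is
\[
\ll\mathcal E(\Lambda):=\frac1L+\frac1L\int_0^L\sum_{0\ne z\in n_t\Lambda}\frac{1_{z\notin\Omega}+B^3/L}{(1+|z|)^3}\,dt,
\]
and \eqref{eq:siegel} gives
\begin{equation}\label{eq:errormean}
\int\mathcal E\,d\Lambda\ll\frac1B+\frac{B^3}L .
\end{equation}

For each $\Lambda$, fix one point $\Theta$ above it. As $\xi$ varies, $D_\alpha\rho(\xi)\Theta$ runs over the whole fiber above $\bar D_\alpha\Lambda$, up to scalars. Therefore
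\begin{equation}\label{eq:reduced}
M_L\varphi(\bar D_\alpha\Lambda)\le\max_\xi\Bigl|\sum_{w\in\Lambda}\gamma_w\,e(w\wedge\xi+\theta q(w))\Bigr|+O(\mathcal E(\Lambda)),
\end{equation}
where
\[
\gamma_w=\frac1L\int_0^L\hat\varphi(u_t\Theta,n_tw)\,1_\Omega(n_tw)\,dt.
\]
These coefficients do not depend on $\theta$. They vanish unless $1/B\le|w_1|\le B$ and $|w_2|\le7BL$. The vector $n_tw$ spends time $O(B^2)$ in $\Omega$, so $\gamma_w\ll B^2/L$.

\subsection{Averaging over the dilations}

Choose a smooth function $W\ge0$ that equals $1$ when $1/B\le|z_1|\le B$ and $|z_2|\le7B$. We take it supported where $1/(2B)\le|z_1|\le2B$ and $|z_2|\le8B$, with derivatives of order $j\le3$ bounded by $O(B^j)$. Define
\[
\mathcal K(A,\xi)=\sum_{w\in\Lambda}W(w_1,w_2/L)\,e\bigl(w\wedge\xi+AL^{-2}q(w)\bigr).
\]
Put $\Lambda'=\diag(L^{1/2},L^{-1/2})\Lambda$, and call $\Lambda$ \emph{good} if $\sigma(\Lambda')\ge1/B$. The other lattices have measure $O(B^{-2})$. We claim that for good $\Lambda$,
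\begin{equation}\label{eq:kernel}
\mathcal K(A,\xi)\ll B^CL(1+|A|)^{-1/2}\qquad(|A|\le L^{1/4}).
\end{equation}

The points $z=(w_1,w_2/L)$ form the lattice $L^{-1/2}\Lambda'$, and $L^{-2}q(w)=q(z)$. Poisson summation gives
\[
\mathcal K(A,\xi)=L\sum_\zeta I(\zeta),\qquad I(\zeta)=\int_{\R^2}W(z)\,e(Aq(z)-\zeta\cdot z)\,dz.
\]
Here $\zeta$ runs over a translate of the dual lattice, which is $L^{1/2}\Lambda'$ turned through a right angle. The points $\zeta$ are therefore at least $L^{1/2}/B$ apart.

At most one of them has $|\zeta|<L^{1/2}/(2B)$. For that point, the second derivative test for integrals, applied in $z_2$, gives $I(\zeta)\ll B^C(1+|A|)^{-1/2}$. For the others, we integrate by parts three times against $e(-\zeta\cdot z)$ and obtain $I(\zeta)\ll B^CL^{3/4}|\zeta|^{-3}$. These terms sum to $O(B^CL^{-3/4})$. This proves \eqref{eq:kernel}. The case $A=0$, $\xi=0$ also shows that
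\[
\sum_w|\gamma_w|^2\ll B^C/L.
\]

We now use the duality argument of Hal\'asz and Montgomery \cite{Mo}. Let $R=\lfloor L^{1/4}\rfloor$. For $1\le r\le R$ put $\theta_r=r/L^2$, let $\alpha_r$ be the corresponding value of $\alpha$, and let $\xi_r$ attain the maximum in \eqref{eq:reduced}. For suitable numbers $\beta_r$ of modulus $1$, the sum of the $R$ maxima equals
\[
\sum_w\gamma_w\sum_{r\le R}\beta_r\,e(w\wedge\xi_r+\theta_rq(w)).
\]
For good $\Lambda$, Cauchy's inequality and \eqref{eq:kernel} bound this by
\[
\Bigl(\sum_w|\gamma_w|^2\Bigr)^{1/2}\Bigl(\sum_{r,r'\le R}|\mathcal K(r-r',\xi_r-\xi_{r'})|\Bigr)^{1/2}\ll B^CR^{3/4}.
\]
For the other lattices we use $M_L\varphi\le1$. The measure $d\Lambda$ is invariant under each dilation. So by \eqref{eq:errormean} and \eqref{eq:reduced},
\[
\int M_L\varphi\,d\Lambda=\int\frac1R\sum_{r\le R}M_L\varphi(\bar D_{\alpha_r}\Lambda)\,d\Lambda\ll B^CL^{-1/16}+\frac1B .
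\]
Taking $B$ to be a small power of $L$ proves \eqref{eq:scalarcase}.

\subsection{The remaining characters of the scalars}

Let $\kappa\in\{0,1\}$ and write $u_h=u_h^\kappa$. Suppose that $\|\varphi\|_3\le1$, and that $\varphi(e(t)\Theta)=e(mt)\varphi(\Theta)$ for an integer $m\ne0$. We apply van der Corput's differencing along the flow, as in \cite{Ve}.

Let $V$ be the derivative along the one-parameter group $v\mapsto m_{vs}$. From $u_hm_{vs}=e(vh)m_{vs}u_h$ we obtain
\[
V(\varphi\circ u_h)=(V\varphi)\circ u_h+2\pi imh\,(\varphi\circ u_h).
\]
Put $\psi_{h,h'}=(\varphi\circ u_h)\,\overline{(\varphi\circ u_{h'})}$. Then $V\psi_{h,h'}=2\pi im(h-h')\psi_{h,h'}+O(1)$. The group $m_{vs}$ preserves each fiber and its measure, so $(V\psi_{h,h'})^\flat=0$. Hence
\[
\psi_{h,h'}^\flat\ll(1+|h-h'|)^{-1}.
\]

For $1\le J\le L$, let $\psi=|A_J\varphi|^2$. This function is invariant under the scalars, and it satisfies $\psi^\flat\ll J^{-1/2}$ and $\|\psi\|_3\ll J^{12}$. Since $A_L\varphi=A_LA_J\varphi+O(J/L)$, Cauchy's inequality gives
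\[
|A_L\varphi|^2\ll|A_L(\psi-\psi^\flat)|+J^{-1/2}+J^2/L^2 .
\]
Apply \eqref{eq:scalarcase} to $\psi-\psi^\flat$. We get
\[
\int(M_L\varphi)^2\,d\Lambda\ll J^{12}L^{-c}+J^{-1/2}+J^2/L^2 .
\]
With $J$ a small power of $L$, this proves \eqref{eq:scalarcase} for $\varphi$, with a smaller $c$ that does not depend on $m$.

Finally, expand a general $\varphi$ with $\varphi^\flat=0$ as $\sum_m\varphi_m$, according to the characters of the scalars. Then $\varphi_0^\flat=0$ and $\|\varphi_m\|_3\ll(1+|m|)^{-2}\|\varphi\|_5$. Summing over $m$ proves Theorem \ref{thm:max}.

\section{Proof of Theorem \ref{thm:equi}}

We may assume that $\eta$ is small. Write $\Theta_x=\Theta_{x,K}$ and
\[
E_x(s)=f(x+Ks)-P_x(x+Ks).
\]
By Taylor's theorem and \eqref{eq:hyp},
\begin{equation}\label{eq:taylor}
|E_x(s)-\kappa s^3|\le\eta\kappa|s|^3,\qquad|E_x'(s)-3\kappa s^2|\le3\eta\kappa s^2 .
\end{equation}

\subsection{Following the flow}

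Suppose first that $\kappa\le1$. Choose $\kappa_0\in\{0,1\}$, put $\epsilon=\eta+|\kappa-\kappa_0|$, and form $A_L$ and $M_L$ with the flow $u^{\kappa_0}$.

The distribution $e(E_x)\Theta_x$ equals $K^{-1/2}\sum e(f(n))\delta_{(n-x)/K}$. Replacing $x$ by $x+Kh$ translates it by $-h$. It follows that
\[
\Theta_{x+Kh}=m_P\tau_{-h}\Theta_x,\qquad P(s)=E_x(s+h)-E_{x+Kh}(s).
\]
The terms involving $f(x+Kh+Ks)$ cancel, so $P$ is a polynomial of degree at most $2$. Let $L\ge2$ and $0\le h\le L$. By \eqref{eq:taylor}, the quadratic polynomial $P(s)-\kappa_0((s+h)^3-s^3)$ is $O(\epsilon L^3)$ on $[-1,1]$, and so are its coefficients. Thus for any differentiable $\psi$ on $\cX$,
\[
\psi(\Theta_{x+Kh})=\psi(u_h^{\kappa_0}\Theta_x)+O(\epsilon L^3\|\psi\|_1).
\]
The hypotheses give $K/(b-a)\le\kappa\eta^2$. So the shift by $Kh$ changes the law of $x$ by $O(L\eta^2)$ in total variation. Averaging over $h$, we obtain
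\[
\E\psi(\Theta_x)=\E A_L\psi(\Theta_x)+O(\epsilon L^3\|\psi\|_1).
\]

Now let $\|\varphi\|_5\le1$, and take $\psi=\varphi-\varphi^\flat$. Every element of $G$ maps fibers to fibers, so $\|M_L\psi\|_\Lip\ll L^4$. By Proposition \ref{prop:base} and Theorem \ref{thm:max},
\[
|\E A_L\psi(\Theta_x)|\le\E M_L\psi(\pi\Theta_x)\ll L^{-c}+\eta^cL^4 .
\]
Proposition \ref{prop:base} also applies to $\varphi^\flat$. We take $L$ to be a small negative power of $\epsilon$, the conclusion being trivial unless $\epsilon$ is small. After smoothing, we have an absolute constant $0<c_1\le1$ such that
\begin{equation}\label{eq:twocases}
\E\varphi(\Theta_{x,K})=\int\varphi\,d\mu+O\bigl((\eta+|\kappa-\kappa_0|)^{c_1}\|\varphi\|_\Lip\bigr).
\end{equation}

\subsection{General $\kappa$}

Put $c_0=c_1/2$. If $\kappa\le\eta^{c_0}$, use \eqref{eq:twocases} with $\kappa_0=0$.

Otherwise $\eta^{c_0}<\kappa\le\eta^{-c_0}$. Put $K_1=\lambda^{-1/3}$ and $\alpha=K/K_1=\kappa^{1/3}$. Then $\Theta_{x,K}=D_\alpha\Theta_{x,K_1}$, and \eqref{eq:hyp} holds with $K_1$ and $\eta^{1/2}$ in place of $K$ and $\eta$. Apply \eqref{eq:twocases} with these parameters and $\kappa_0=1$ to the function $\varphi\circ D_\alpha$. Since $\|\Ad D_\alpha\|\ll\alpha^2+\alpha^{-2}$, the error is
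\[
\ll\eta^{c_1/2}\,\eta^{-2c_0/3}\|\varphi\|_\Lip=\eta^{c_1/6}\|\varphi\|_\Lip .
\]
This proves Theorem \ref{thm:equi}.

\section{Proof of Theorem \ref{thm:main}}\label{sec:mainproof}

It remains to pass from smooth weights to sharp cutoffs, uniformly along the curve. We may again assume that $\eta$ is small.

Let $Y_x$ be the step function on $\R$ with $Y_x(0)=0$ and increments
\[
Y_x(s')-Y_x(s)=K^{-1/2}\sum_{x+Ks<n\le x+Ks'}e(P_x(n)).
\]
Let $\epsilon$ be a power of two with $\eta\le\epsilon\le1$. We apply Lemmas \ref{lem:weyl} and \ref{lem:short} with $H=\epsilon K\ge1$ and $y=f''(x)$. By \eqref{eq:ell},
\begin{equation}\label{eq:modulus}
\E\sup_{|s-s'|\le\epsilon}|Y_x(s')-Y_x(s)|\ll\epsilon^{1/2}\bigl(1+(\epsilon K\ell)^{-1/2}\bigr)\ll\epsilon^{1/2}.
\end{equation}
In particular $\E\|Y_x\|\ll1$. Integration by parts gives
\[
Y^\epsilon_{\Theta_x}(s)=-\int_{-1}^1\chi'(r)\bigl(Y_x(s+\epsilon r)-Y_x(\epsilon r)\bigr)\,dr.
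\]
So \eqref{eq:modulus} also implies $\E\|Y_x-Y^\epsilon_{\Theta_x}\|\ll\epsilon^{1/2}$.

Let $\cI$ be the linear map $Y\mapsto Z_\kappa$ in \eqref{eq:Zdef}. Its norm on bounded functions on $[0,1]$ is $O(1+\kappa)$. Partial summation gives
\[
Z_{x,K}(s)=e(E_x(s))Y_x(s)-\int_0^sY_x(r)\,d\,e(E_x(r))+O(K^{-1/2}).
\]
By \eqref{eq:taylor}, this differs from $\cI Y_x(s)$ by $O(\eta^{1/2}+\eta(1+\kappa)^2\|Y_x\|)$. Together with Proposition \ref{prop:limit}, these estimates give
\begin{equation}\label{eq:approx}
\E\|Z_{x,K}-\cI Y^\epsilon_{\Theta_x}\|+\E\|Z_\kappa-\cI Y^\epsilon_\Theta\|\ll(1+\kappa)^2\epsilon^{1/2},
\end{equation}
where $\Theta$ has law $\mu$.

Let $\Phi:C[0,1]\to[-1,1]$ be $1$-Lipschitz. Let $\nu$ be the continuous function that is $0$ on $[0,1]$, linear on $[1,2]$ and $1$ on $[2,\infty)$. Define
\[
\varphi(\Theta)=\Phi(\cI Y_\Theta^\epsilon)\,\nu\bigl(\sigma(\pi\Theta)/\epsilon\bigr).
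\]
The second factor has Lipschitz norm $O(1)$. It differs from $1$ with probability $O(\epsilon)$, both under $\mu$ and, by Lemma \ref{lem:short}, at $\Theta_x$.

The Lie algebra acts on test functions by differential operators with polynomial coefficients. So by Lemma \ref{lem:height}, the first Lie derivatives of $\Theta\mapsto Y_\Theta^\epsilon(s)$ are $O(\sigma(\pi\Theta)^{-1/2}\epsilon^{-C})$, uniformly for $0\le s\le1$. Hence $\|\varphi\|_\Lip\ll(1+\kappa)\epsilon^{-C}$. Theorem \ref{thm:equi} and \eqref{eq:approx} now give, for $\kappa\le\eta^{-c_0}$,
\[
|\E\Phi(Z_{x,K})-\E\Phi(Z_\kappa)|\ll(1+\kappa)^2\bigl(\epsilon^{1/2}+\eta^c\epsilon^{-C}\bigr).
\]
Choose $\epsilon$ comparable to a small positive power of $\eta$. The right side is then $O((1+\kappa)^2\eta^{c_2})$ for some absolute $c_2>0$. Theorem \ref{thm:main} follows with $c=\min\{c_0,c_2/3\}$.

\section{Further questions}\label{sec:questions}

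Does $Z_\kappa$ converge to planar Brownian motion as $\kappa\to\infty$? The moments in Proposition \ref{prop:limit} are consistent with this, but we have not proved it. By Corollary \ref{cor:fixed}, a positive answer would give a central limit theorem, for each of the phases considered here, on pieces somewhat longer than $|f'''|^{-1/3}$.

We have made no attempt to optimize $c$. How large can $\kappa$ be in Corollary \ref{cor:fixed} when $F$ is smooth? For sums of $n^{it}$ with $N=t^{1/2}$, the whole sum corresponds to $\kappa\asymp t$.

Is there a version of Theorem \ref{thm:max} in several variables? It would be a step toward extending the limit laws of \cite{GMO} to multidimensional sums with a general phase.

\end{document}
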